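\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\PR}{\mathrm{Pr}}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\ee}{\mathbf e}
\newcommand{\am}{\mathbf a}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

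\title{Justification of the Time-Dependent Ghost Effect for the Boltzmann Equation between Heated Plates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a slowly moving gas with temperature variations of order one, the formal diffusive limit of the Boltzmann equation is the ghost-effect system, with thermal creep at the walls. We justify this limit for three-dimensional, time-dependent flows of hard spheres between two diffusely reflecting plates. The result holds to every order in the Knudsen number, on any compact time interval on which the limit flow is smooth, and with no smallness of the temperature variation. The only further hypothesis on the flow is that every acoustic mode loses energy in the wall layers. This explicit condition always holds if each plate has a uniform temperature. It cannot be dropped: if a simple mode gains energy, the expansion is nonlinearly unstable on a time scale that vanishes with the Knudsen number.

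\medskip
Keywords: Boltzmann equation, diffusive scaling, ghost effect, thermal creep, acoustic boundary layer

\medskip
AMS: 35Q20, 76P05, 35B25, 35B35
\end{abstract}

\tableofcontents

\section{Introduction}

We study a gas of hard spheres between two parallel plates. In the diffusive scaling its distribution function obeys
\begin{equation}\label{BE}
\e\p_tF+v\cdot\nabla F=\frac1\e Q(F,F),\qquad x\in\Omega=\mathbb T^2\times(0,1),\quad v\in\R^3.
\end{equation}
Here $\e$ is the Knudsen number, $\mathbb T^2=\R^2/(L_1\mathbb Z\times L_2\mathbb Z)$, and $Q$ is the symmetric bilinear operator with
$$
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\sigma|\,\big(F(\tilde v)F(\tilde v_*)-F(v)F(v_*)\big)\,d\sigma\,dv_*,
$$
where $\tilde v=v-((v-v_*)\cdot\sigma)\sigma$ and $\tilde v_*=v+v_*-\tilde v$. Its gain part is denoted by $Q^+$. Let
$M_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$.
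The plates are at rest, have a smooth temperature $\theta_w(t,x)>0$, and reflect diffusely. With $n$ the outer normal,
\begin{equation}\label{BC}
F=\sqrt{2\pi/\theta_w}\,M_{[1,0,\theta_w]}\int_{v_*\cdot n>0}F(v_*)\,v_*\cdot n\,dv_*,\qquad x\in\p\Omega,\ v\cdot n<0 .
\end{equation}

Suppose that $F$ differs by $O(\e)$ from a local Maxwellian $M_{[\rho,\e u,\theta]}$ whose density and temperature are not close to constants. The formal limit is then the ghost-effect system \cite{KGF,DEL,Sone,BGLY}
\begin{equation}\label{GE}
\begin{cases}
\rho\theta=P(t),\qquad \rho_t+\dv(\rho u)=0,\\[1mm]
\rho(u_t+u\cdot\nabla u)+\nabla\pi=\dv\big[\mu(\nabla u+\nabla u^T)-P^{-1}(\beta_1\theta\nabla^2\theta+\beta_2\nabla\theta\otimes\nabla\theta)\big]^\circ,\\[1mm]
\frac32P'+\frac52P\dv u=\dv(\kappa\nabla\theta),
\end{cases}
\end{equation}
with Maxwell's thermal creep condition
\begin{equation}\label{creep}
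\theta=\theta_w,\qquad u=\beta_0P^{-1}\sqrt{\theta_w}\,\nabla'\theta_w\qquad\text{on }\p\Omega .
\end{equation}
Here $^\circ$ denotes the traceless part, $\nabla'$ the tangential gradient, $\mu(\theta)$ the viscosity and $\kappa(\theta)$ the heat conductivity. The $\beta_i$ are constants determined by $Q$. The physical velocity $\e u$ disappears in the limit, but $u$ changes the temperature at order one. The creep and the thermal stress which drive $u$ are absent from the Navier--Stokes theory \cite{SATSB}.

The diffusive limit is well understood near a global Maxwellian, see \cite{DEL,GSR,Guo06,EGKM,JM} and the references therein. Much less is known near a non-trivial profile. Levermore, Sun and Trivisa \cite{LST} solved \eqref{GE} locally in time without boundaries. Huang, Wang, Wang and Yang \cite{HWWY} justified the limit, globally in time, for a one-dimensional diffusion wave of small strength on the whole line. In that setting there is no creep, and the thermal stress only changes $\pi$. Esposito, Guo, Marra and Wu \cite{EGMW1,EGMW2} justified the stationary problem in bounded domains when $\nabla\theta_w$ is small. For the Navier--Stokes--Fourier equations, large temperature variations were treated by Alazard \cite{Alazard} without boundaries, and recently in \cite{GJJO} with insulated no-slip walls. We know of no derivation of the time-dependent problem \eqref{GE}--\eqref{creep} from the Boltzmann equation, even for small variations. This paper gives one for variations of any size.

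Time dependence and heated walls together create a difficulty which neither creates alone. The gas carries sound of frequency $\e^{-1}$. Sound has wall layers of width $\sqrt\e$, in which its energy changes at the rate $\e^{-1/2}$. At constant temperature this is a damping \cite{DGLM,JM}. Along a wall with a temperature gradient it can be a gain. This is the classical thermoacoustic mechanism of Rayleigh, Kramers and Rott \cite{Rayleigh,Kramers,Rott,Swift}. System \eqref{GE} contains no sound and cannot detect it. We prove that the limit is valid when all modes are damped (Theorem \ref{main}), and that the expansion is unstable when a simple mode is amplified (Theorem \ref{converse}).

The energy identity for the remainder contains one singular term, which is $\e^{-1}$ times a product of the entropy and velocity perturbations. We split it according to the frequency in time. Below the acoustic frequencies the velocity gains a full factor $\e$. For this we use a dual Stokes problem, an idea from \cite{EGMW1}, and add a dual Knudsen layer that removes the boundary term. Far above the lowest acoustic frequencies the entropy equation makes the term small. In between only finitely many modes matter, and we derive their amplitude equations with boundary layer test functions as in \cite{DGLM,JM}. Large temperature ratios are handled by giving the Maxwellian weight a very small polynomial tail, a variant of the splittings in \cite{Caflisch,GMM}. The passage from $L^2$ to $L^\infty$ follows Guo \cite{Guo10}.

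Section 2 constructs the profile and states the results. Section 3 proves the linear a priori estimate, and Section 4 deduces the theorems.

\medskip
\noindent\textbf{Notations:} $a\ls b$ means $a\le Cb$ with $C$ independent of $\e$. The norms of $L^2(\Omega)$ and $H^k(\Omega)$ are $\|\cdot\|$ and $\|\cdot\|_k$. We write $\br v=(1+|v|^2)^{1/2}$, and a prime on a vector denotes its first two components. The distance to $\p\Omega$ is $d$, and $\iota=e^{-cd/\e}$ with a small $c>0$. The function $\chi$ is a smooth cutoff, equal to $1$ near $0$ and supported in $[0,\frac14)$. A quantity is \emph{negligible} if it is $O(\e^k)$ for every $k$.

\section{Construction of Profile and the Main Result}

From now on $(\theta,u,P,\pi)$ is a smooth solution of \eqref{GE}--\eqref{creep} on $[0,T]\times\bar\Omega$ with $\theta,P>0$. Put
$$
M=M_{[1/\theta,0,\theta]},\quad b=\nabla\log\theta,\quad E=\frac{|v|^2}{2\theta}-\frac52,\quad A=Ev,\quad B=v\otimes v-\frac{|v|^2}3I .
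$$
The limit Maxwellian is $PM$, and $v\cdot\nabla M=MA\cdot b$. Let
$$
\LL g=-2Q(PM,g)=\nu g-\KK g,\qquad L\psi=M^{-1}\LL(M\psi),\qquad \nu\approx\br v .
$$
The operator $L$ is self-adjoint in $L^2(Mdv)$. Its kernel is spanned by $1,v,|v|^2$, and it is coercive with weight $\nu$ on the orthogonal complement \cite{Grad}. We call $g$ \emph{microscopic} if $\int g\,(1,v,|v|^2)dv=0$. We call it \emph{Gaussian} if $g$ and its $(t,x)$-derivatives are $O(M^a)$ for every $a<1$. The inverse of $\LL$ preserves microscopic Gaussian functions \cite{Grad,Caflisch}. With $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$,
$$
\mu=\frac P\theta\int M\hat B_{12}B_{12}\,dv,\qquad \kappa=P\int M\hat A_1A_1\,dv,\qquad \PR=\frac{5\mu}{2\kappa}.
$$
Both $\mu$ and $\kappa$ are constant multiples of $\sqrt\theta$, so the Prandtl number $\PR$ is a constant.

Remainders are measured with the weights
\begin{equation}\label{weight}
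W=M+\eta\br v^{-q},\quad \eta=\exp(-\e^{-1/2}),\qquad \varpi=\br v^{-3}\sqrt W,\qquad \|R\|_\infty=\sup_{x,v}|R|/\varpi .
\end{equation}
The large exponent $q$ is fixed in Lemma \ref{coll}. Note that $\br v^{-3}\sqrt M\le\varpi\ls\br v^{-q/2}$.

\subsection{Construction of profile}

The expansion is the one of Sone \cite{Sone}; see also \cite{GHW,EGMW2}. We need it to all orders, and start with its two linear problems. We describe the wall $x_3=0$, the other being symmetric. A subscript $w$ denotes the value at the wall. A \emph{layer function} is a function of $(t,x',y,v)$, $y\ge0$, each of whose $(t,x')$-derivatives is $O(e^{-cy}M_w^a)$ for every $a<1$ and some $c>0$.

\begin{lemma}\label{milne}
Let $h(t,x',v)$ be Gaussian and let $S$ be a layer function. There are a unique layer function $K$ and unique smooth functions $a_0(t,x')\in\R$, $a(t,x')\in\R^3$ such that $v_3\p_yK+\LL_wK=S$ and
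$$
h+M_w(a_0E+a\cdot v)+K|_{y=0}\quad\text{satisfies \eqref{BC}}.
$$
If $S=0$ and $h$ is microscopic and even in $v'$, then $a=0$.
\end{lemma}

\pf We use the classical theorem on the Milne problem, see \cite{BCN,CGS} and, for weighted $L^\infty$ versions, \cite{HW,EGMW2}. Suppose that the incoming datum is $O(\br v^{-3}\sqrt{M_w})$, and that the source is microscopic and $O(e^{-cy}\br v^{-3}\sqrt{M_w})$. Then there is a unique bounded solution with zero mass flux. It converges exponentially, with the same weight and with linear bounds, to an element of $\ker\LL_w$.

The Gram matrix of $1,v,|v|^2$ with weight $v_3^2M_w$ is invertible. Hence there is a layer function $K^0$ with values in $v_3\ker\LL_w$ such that $S-v_3\p_yK^0$ is microscopic. Choose $a_3$ so that $h^0=h+K^0|_{y=0}+a_3v_3M_w$ has zero mass flux. Solve the Milne problem with source $S-v_3\p_yK^0-\LL_wK^0$ and incoming datum $-h^0$. The solution $\Phi$ tends to $\Phi_\infty=M_w(a_*+a_0E+a'\cdot v')$. Both $h^0+\Phi|_{y=0}$ and $a_*M_w$ satisfy \eqref{BC}, so $K=K^0+\Phi-\Phi_\infty$ is a solution.

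Uniqueness follows from the energy inequality, and it implies the last assertion by symmetry. For $\frac12\le a<1$, Grad's estimate shows that $\nu^{-1}\KK$ is small at large $|v|$ in the weight $M_w^a$. Integration along characteristics therefore gives the bound with this weight. Difference quotients give the smoothness in $(t,x')$. \qed

\begin{lemma}\label{linghost}
Consider the linearization of \eqref{GE} for unknowns $(\dot\theta,\dot u,\dot P,\dot\pi)$, with smooth sources and boundary conditions $\dot\theta=g_0$, $\dot u=g_1+\dot Pg_2$, where the $g_i$ are smooth. It has a smooth solution on $[0,T]\times\bar\Omega$. If the sources, $g_0$ and $g_1$ vanish to infinite order at $t=0$, the solution can be chosen to do so too.
\end{lemma}

\pf The mass and energy equations in \eqref{GE} are equivalent to
\begin{equation}\label{GE2}
\begin{gathered}
\tfrac52\rho(\theta_t+u\cdot\nabla\theta)-\dv(\kappa\nabla\theta)=P',\qquad
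\tfrac32|\Omega|P'=\int_{\p\Omega}\big(\kappa\p_n\theta-\tfrac52Pu\cdot n\big),\\
\nabla\big(\tfrac52P\dv u-\dv(\kappa\nabla\theta)\big)=0 .
\end{gathered}
\end{equation}
Extend coefficients and data to $t\ge-1$, with data vanishing near $t=-1$, and subtract extensions of the boundary values. We seek $\dot\theta\in H^{4,2}$, $\dot u\in H^{2,1}$ and $\dot P\in H^2_t$ with zero initial traces. These are the parabolic Sobolev spaces with weight $e^{-\lambda t}$, a factor $\lambda$ counting as one time derivative.

The first equation in \eqref{GE2} is a heat equation for $\dot\theta$, and the second is an ordinary differential equation for $\dot P$. The third, with the momentum equation, is a Stokes system with prescribed divergence. Its solution is bounded in $H^{2,1}$ by the force in $L^2$ and the divergence in $L^2_tH^1\cap H^1_t(H^1)'$, cf.\ \cite{FS}. The force contains at most three space derivatives of $\dot\theta$. The part of the divergence which involves $\dot\theta$ is, up to its mean, the divergence of a first order expression in $\dot\theta$. The trace inequality thus gives, for large $\lambda$,
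$$
\|\dot\theta\|_{H^{4,2}}\ls\|\dot u\|_{H^{2,1}}+\|\dot P\|_{H^2_t}+\text{data},\qquad
\|\dot u\|_{H^{2,1}}+\|\dot P\|_{H^2_t}\ls\lambda^{-1/4}\|\dot\theta\|_{H^{4,2}}+\text{data}.
$$
So the iteration is a contraction. Difference quotients give all time derivatives. Elliptic regularity, applied in turn to $\dot u$ and $\dot\theta$, gives all space derivatives. \qed

\begin{proposition}\label{profile}
There are Gaussian functions $F_k$ and layer functions $K_k$ at each wall, with $F_0=PM$ and $K_0=0$, such that for every $n\ge1$
$$
F^{[n]}=\sum_{k=0}^{n+1}\e^k\big(F_k+\chi(d/\sqrt\e)K_k|_{y=d/\e}\big)=:PM+\e G
$$
satisfies \eqref{BC} exactly, and
\begin{equation}\label{resid}
\big\|\nu^{-1}\big((\e\p_t+v\cdot\nabla)F^{[n]}-\e^{-1}Q(F^{[n]},F^{[n]})\big)\big\|_\infty\ls\e^{n+1}.
\end{equation}
The function $F_1$ is the sum of a radial and an odd function of $v$, and $\int vF_1dv=\rho u$. The bounds
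\begin{equation}\label{G}
|G|\ls\varpi,\qquad |G-F_1|\ls(\iota+\e)\varpi
\end{equation}
hold, also for time derivatives. The negative part of $F^{[n]}$ is negligible in $\|\cdot\|_\infty$.
\end{proposition}

\pf For arbitrary $U=(\theta,u,P,\pi)$ put $\mathcal M=M_{[(P+\e^2\pi)/\theta,\e u,\theta]}$ and $F=\mathcal M+\e\mathcal G$, with $\mathcal G$ microscopic. As in \cite{LYY,BGLY}, the microscopic part of \eqref{BE} is
$$
-2Q(\mathcal M,\mathcal G)=-\Pi^\perp_{\mathcal M}(\e\p_t+v\cdot\nabla)F+\e Q(\mathcal G,\mathcal G),
$$
where $\Pi^\perp_{\mathcal M}$ is the microscopic projection at $\mathcal M$. This determines $\mathcal G$ as a formal power series in $\e$, whose coefficients are differential expressions in $U$. The first one is $-PM\hat A\cdot b$, which is odd in $v$ and carries no stress. Divide the conservation laws of mass, momentum and energy by $\e$, $\e^2$ and $\e$. They become formal power series whose leading term is \eqref{GE}; this is the computation in \cite{BGLY,Sone}.

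Now insert $U=\sum\e^kU_k$, where $U_0$ is the given solution. For $k\ge1$, $U_k$ must solve the linearization of \eqref{GE}, with sources depending on $U_0,\dots,U_{k-1}$. The coefficients of $F$ have the form
$$
F_k=PM\Big(\frac{P_k}P+\frac{\theta_k}\theta E+\frac{u_{k-1}\cdot v}\theta\Big)+h_k ,
$$
where $h_k$ depends only on $\theta_{k-1}$, $P_{k-1}$ and $U_0,\dots,U_{k-2}$.

Add layers $\sum\e^kK_k$ and expand the $F_j$ in powers of $x_3=\e y$. This gives $v_3\p_yK_k+\LL_wK_k=S_k$. Here $S_1=0$, and $S_k$ depends on the earlier layers and on the wall values of $\p_3^iF_j$ with $i+j<k$. Lemma \ref{milne} determines $K_k$ and the wall values of $\theta_k$ and $u_{k-1}$. For $k=1$ the condition on $u_0$ is \eqref{creep}, and this defines $\beta_0$.

Suppose that $U_0,\dots,U_{k-1}$ are known. Then so are $K_k$ and $\theta_k|_{\p\Omega}$. The layer problem of order $k+1$ contains only two unknown quantities, $\p_3\theta_k$ and $P_k$. The first enters through a multiple of $M\hat A_3$, so it does not affect $u_k|_{\p\Omega}$. The second enters affinely. Hence Lemma \ref{linghost} gives $U_k$, and the induction continues.

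Each $F_k+K_k$ satisfies the linear condition \eqref{BC}. Taylor's formula gives \eqref{resid} and \eqref{G}, because $M_w^a\ls M^{a'}$ for $a'<a$, $d\le\sqrt\e$ and small $\e$. Finally $|G|\ls M^a$ for every $a<1$. So $F^{[n]}<0$ forces $M^{1-a}\ls\e$, and taking $a$ close to $1$ proves the last assertion. \qed

\subsection{Main result}

The acoustic modes at time $t$ are the complex solutions $e\ne0$ of
\begin{equation}\label{modes}
\mathcal A(t)e:=-\tfrac53\dv(\theta\nabla e)=\omega^2e\ \text{ in }\Omega,\qquad \p_ne=0\ \text{ on }\p\Omega,\qquad\omega>0 .
\end{equation}
Let $\omega_1(t)$ be the lowest frequency. For two modes with the same frequency define
\begin{equation}\label{form}
\mathcal W_t(e,\tilde e)=\int_{\p\Omega}\theta_w^{3/4}\Big(\frac{e\,\nabla'\theta_w\cdot\nabla'\tilde e}{1+\sqrt\PR}-\sqrt\PR\,\theta_w\nabla'e\cdot\nabla'\tilde e-\frac25\omega^2e\,\tilde e\Big)dx'.
\end{equation}
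The three terms are the thermal drive, the viscous loss and the thermal loss known in acoustics \cite{Kramers,Rott,Swift}. Our hypothesis is the \emph{Rayleigh condition}
\begin{equation}\label{Ray}
\re\big((1+i)\mathcal W_t(e,\bar e)\big)<0\qquad\text{for every }t\in[0,T]\text{ and every acoustic mode }e .
\end{equation}

\begin{theorem}\label{main}
Let $(\theta,u,P,\pi)$ be any smooth solution of \eqref{GE}--\eqref{creep} on $[0,T]\times\bar\Omega$, with $\theta,P>0$, which satisfies \eqref{Ray}. There is $m\ge3$ such that the following holds for every $n\ge2m$ and all sufficiently small $\e$. If
$$F^\e_0\ge0,\qquad\|F^\e_0-F^{[n]}(0)\|_\infty\le\e^n,$$
then \eqref{BE}--\eqref{BC} has exactly one mild solution on $[0,T]$ with datum $F^\e_0$ and
\begin{equation}\label{err}
\sup_{0\le t\le T}\|F^\e(t)-F^{[n]}(t)\|_\infty\le\e^{n-m}.
\end{equation}
This solution is nonnegative. Its density $\rho^\e$, bulk velocity $\e u^\e$ and temperature $\theta^\e$ satisfy
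\begin{equation}\label{conv}
|\rho^\e-\rho|+|\theta^\e-\theta|\le C\e,\qquad |u^\e-u|\le C\big(\e+e^{-cd/\e}\big)\qquad\text{on }[0,T]\times\Omega .
\end{equation}
\end{theorem}

The positive part of $F^{[n]}(0)$ is always an admissible datum.

\begin{corollary}\label{cor}
{\rm(i)} Let $k_\Omega^2$ be the first positive Neumann eigenvalue of $-\Delta$ in $\Omega$. Theorem \ref{main} applies whenever
\begin{equation}\label{suff}
|\nabla'\theta_w|^2<\tfrac43\sqrt\PR\,(1+\sqrt\PR)^2\,k_\Omega^2\;\theta_w\min_{\bar\Omega}\theta(t,\cdot)\qquad\text{on }[0,T]\times\p\Omega .
\end{equation}
In particular, it applies to every smooth solution if the temperature of each plate depends only on time.

{\rm(ii)} Suppose that the solution in Theorem \ref{main} extends smoothly to $t\le0$ as a constant state at rest. Then the global Maxwellian of that state is an admissible datum, so no preparation is needed.
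\end{corollary}

With the numerical value $\PR\approx0.66$, the constant in \eqref{suff} is about $3.5$. For example, \eqref{suff} then covers $\theta_w=1-\frac12\cos2\pi x_1$ with $L_1=L_2=1$, as long as $\theta\ge\frac12$.

The next result shows that \eqref{Ray} is not a technical restriction.

\begin{theorem}\label{converse}
Suppose that at some time \eqref{modes} has a simple eigenvalue whose real mode satisfies $\mathcal W_t(e,e)>0$. Then there are $t_0\in(0,T)$ and $c>0$ with the following property. For every $n\ge5$ and all small $\e$, there is a nonnegative solution of \eqref{BE}--\eqref{BC} on an interval $[t_0,t_\e]$, with $t_\e-t_0\le C_n\sqrt\e\log\frac1\e$, such that
$$
\|F^\e(t_0)-F^{[n]}(t_0)\|_\infty\le\e^n,\qquad \sup_{[t_0,t_\e]\times\Omega}\int|F^\e-F^{[n]}|\,dv\ge c\e^4 .
$$
\end{theorem}

\begin{remark}
Theorem \ref{converse} disproves \eqref{err}. It does not say that the leading order limit \eqref{conv} fails. Neutral modes, curved walls and ill-prepared data are not treated here. As usual for Hilbert expansions, the smooth limit flow is taken as given.
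\end{remark}

\begin{remark}
There are smooth temperature fields with an amplified simple mode. Let $L_1>\max(2,L_2)$ and $\theta^0=1+a\cos(4\pi x_1/L_1)$ with small $a\ne0$. The lowest mode $e(x_1)$ of $\theta^0$ is simple. For any $\theta_w$, the field $\theta^0+\chi(d/r)(\theta_w-\theta^0)$ has wall value $\theta_w$. As $r\to0$ its lowest mode tends to $e$ in $H^1$, with all tangential derivatives bounded in $H^1$. So \eqref{form} tends to
$$
\int_{\p\Omega}\theta_w^{7/4}\Big(-\frac{4\,\p_1(e\,\p_1e)}{7(1+\sqrt\PR)}-\sqrt\PR\,(\p_1e)^2\Big)-\frac25\omega^2\int_{\p\Omega}\theta_w^{3/4}e^2 .
$$
The bracket is positive near the maximum of $e$. The whole expression is positive if $\theta_w-1$ is a large bump placed there.
\end{remark}

\section{Stability Analysis}

Section 3.1 sets up the linear problem and states the a priori estimate. Section 3.2 gives the energy inequality and a fluid-type system. Sections 3.3 and 3.4 estimate the velocity and the acoustic modes, and Section 3.5 closes the estimate.

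\subsection{Reformulated system}

The difference $R=F-F^{[n]}$ satisfies \eqref{BC} and
\begin{equation}\label{lin}
\e\p_tR+v\cdot\nabla R+\e^{-1}\LL R=2Q(G,R)+\e S,
\end{equation}
where $\e S$ is $\e^{-1}Q(R,R)$ minus the residual in \eqref{resid}. In this section $S$ is an arbitrary real source. By \eqref{BC}, $R=jM$ for incoming velocities, with a scalar $j(t,x)$. Write $R=Wf$ and decompose orthogonally in $L^2(Mdv)$:
$$
f=p+\frac{w\cdot v}\theta+cE+f^\perp,\qquad s=\frac52c-p .
$$
Thus $p,w,c,s$ are the perturbations of pressure, velocity, temperature and entropy, and
\begin{equation}\label{quad}
\theta\int Mf^2dv=\frac35p^2+\frac25s^2+\frac{|w|^2}\theta+\theta\int M|f^\perp|^2dv .
\end{equation}
Put $|g|_\pm^2=\int\br v^{\pm1}g^2W^{-1}dv$. Let $|\KK|$ denote $\KK$ with all its terms counted positively.

\begin{lemma}\label{coll}
If $q$ is large and $\e$ is small, then:

{\rm(a)} $|\nabla_{t,x}\log W|\ls\min(\br v^2,\e^{-1/2})$;

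{\rm(b)} $|Q(g,h)|_-\ls|g|_+|h|_+$ and $\|\nu^{-1}Q(g,h)\|_\infty\ls\|g\|_\infty\|h\|_\infty$, and likewise for $Q^+$;

{\rm(c)} $|\KK|\varpi\le\frac14\nu\varpi$ for $|v|\ge r_0$, with $r_0\ge1$ independent of $\e$;

{\rm(d)} $\int f\,\LL(Wf)\,dv\ge c_0|Wf^\perp|_+^2-C\eta\int Wf^2dv$ for some $c_0>0$.
\end{lemma}

\pf Part (a) follows from $M/W\le\min(1,\eta^{-1}\br v^qM)$. Carleman's representation is
$$
Q^+(g,h)(v)=C\int\frac{g(\tilde v)}{|v-\tilde v|}\int_{v+(v-\tilde v)^\perp}h\;d\tilde v .
$$
The integral of $\br v^{-l}$ over a plane at distance $r$ from the origin is $2\pi\br r^{2-l}/(l-2)$. For large $l$ this yields the known bounds (cf.\ \cite{AEP,GMM})
\begin{equation}\label{carl}
Q^+(\br v^{-l},\br v^{-l})\le C_l\br v^{1-l},\qquad \limsup_{|v|\to\infty}\br v^{l-1}Q^+(M,\br v^{-l})\le C/l .
\end{equation}
Combine them with $Q^+(M,M)\ls\br vM$ and with Grad's estimates for the weight $\br v^{-3}\sqrt M$. We obtain (c), the second half of (b), and $Q^+(W,W)\ls\br vW$.

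For $g_1,g_2\ge0$ the Cauchy inequality gives
\begin{equation}\label{CS}
Q^+(g_1f_1,g_2f_2)^2\le Q^+(g_1,g_2)\,Q^+(g_1f_1^2,g_2f_2^2).
\end{equation}
Also $\int Q^+(g,h)dv=C\iint|v-v_*|g(v)h(v_*)$. Taking $g_1=g_2=W$ proves the first half of (b), the loss term being elementary.

Now take $g_1=M$ and $g_2=g:=\br v^{-q}$ in \eqref{CS}. By \eqref{carl}, if $q$ and then $r$ are large, the operator $f\mapsto\mathbf 1_{|v|>r}\KK(gf)$ has norm at most $\frac14$ from $L^2(\nu g)$ to $L^2(1/\nu g)$. Without the cutoff it is bounded. Hence
$$
\int f\LL(gf)\,dv\ge\frac12\int\nu gf^2dv-C\int_{|v|\le r}f^2dv .
$$
Multiply by $\eta$ and add the coercivity inequality for $\int f\LL(Mf)dv$. This gives (d). \qed

\begin{lemma}\label{Linf}
If $\|R(t_1)\|_\infty$ and $\sup_t\|S/\nu\|_\infty$ are finite, then \eqref{lin}, \eqref{BC} has a unique mild solution, which grows at most like $Ce^{C(t-t_1)/\e^2}$. On any interval $[t_1,t_2]$,
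$$
\sup_t\|R\|_\infty\ls\|R(t_1)\|_\infty+\e^2\sup_t\|S/\nu\|_\infty+[R].
$$
Here $[R]$ is the supremum of $\e^{-5}\iiint|R|\,dv\,dx\,dt$ over boxes in $[t_1,t_2]\times\Omega$ with sides at most $\e^2$ in time and $\e$ in space.
\end{lemma}

\pf We follow \cite{Guo10}. Use the variables $t/\e^2$ and $x/\e$. By Lemma \ref{coll}(a), $R/\varpi$ is damped along characteristics at the rate $\nu(1+O(\sqrt\e))$. The term $Q(G,R)$ contributes $O(\e)\sup\|R\|_\infty$. For $|v|\le r$ the kernel of $\KK$ is uniformly integrable against $\varpi$, so that
\begin{equation}\label{Kloc}
|\KK R|\le\nu\varpi\big(r^{-1}\|R\|_\infty+C_r\varrho\big),\qquad\varrho=\int|R|dv .
\end{equation}
With Lemma \ref{coll}(c), Duhamel's formula bounds $\sup\|R\|_\infty$ by the data and $C\sup\varrho+C\sup|j|$.

Insert Duhamel's formula once more, in the velocity integrals that define $j$ and $\varrho$. Velocities $|v|>r$ and flight times $t'\notin[r^{-1},r]$ contribute a fraction of $\sup\|R\|_\infty$ that tends to zero as $r\to\infty$. For the rest use \eqref{Kloc} and the change of variables $v\mapsto x-t'v$. The term with $\varrho$ is then at most $C_r[R]$. A backward characteristic from an outgoing velocity must cross the whole slab to reach a wall. So $j$ enters its own bound only with a factor $e^{-c/\e}$. This bounds $j$, then $\varrho$, and proves the estimate.

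The same factor $e^{-c/\e}$ allows us to solve the damped transport equation with \eqref{BC} by a Neumann series. On a time interval of length $c\e^2$, with $c$ small, the above bounds make the Duhamel map a contraction. This gives existence, uniqueness and the growth bound. \qed

We now localize in time. Extend the $U_k$, and hence $\theta,P,G$, slightly beyond $[0,T]$. Fix $t_0\in[0,T]$ and a small $\delta>0$. Take $\varsigma_0\in C_c^\infty(\R)$ with $\varsigma_0(r)=r$ on $[-1,1]$. In the rest of this section $\theta,P,G$ are evaluated at the time
$$\varsigma(t)=t_0+\delta\varsigma_0((t-t_0)/\delta).$$
Then \eqref{lin} is defined for all $t\in\R$ and is unchanged for $|t-t_0|\le\delta$.

Let $\lambda\ge\log\frac1\e$. We consider mild solutions which vanish for very negative $t$, and write $R,S$ for $e^{-\lambda t}R,e^{-\lambda t}S$. Thus $\p_t$ becomes $\lambda+\p_t$. With $\tau$ the frequency in time, put
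$$
z=\lambda+i\tau,\qquad\zeta=\e z,\qquad\ell=|z|^{-1/2}.
$$
Triple bars denote $L^2$ norms in all variables, with the weight $W^{-1}$ for functions of $v$. The subscripts $\pm$ have the same meaning as before. Define
\begin{gather*}
\mathcal D=\e^{-2}\tn{Wf^\perp}_+^2+\e^{-1}\int_\R\int_{\p\Omega}\int\frac{(R-jM)^2}W|v\cdot n|,\qquad
X_0=\mathcal D^{1/2}+\lambda^{1/2}\tn R,\\
X=X_0+\tn S_-+\frac1\e\Big(\int_{|\zeta|\le\omega_1(t_0)/2}\Big\|\int v\hat S\,dv\Big\|^2d\tau\Big)^{1/2}.
\end{gather*}
Since $\lambda\to\infty$, we have $\tn R_+=o(X_0)$ as $\e\to0$.

For each eigenvalue $\omega^2>0$ of $\mathcal A(t_0)$, take a real orthonormal basis $(e_k)$ of its eigenspace and define the matrix
\begin{equation}\label{Gamma}
(\Gamma_0)_{kl}=\frac{5(1+i)\sqrt{D_*}}{6\sqrt2\,\omega^{3/2}}\,\mathcal W_{t_0}(e_k,e_l),\qquad\text{where}\quad D:=\frac{2\kappa\theta}{5P}=D_*(t)\theta^{3/2}.
\end{equation}
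We say that a family of pairs $(\e,\lambda)$ satisfies \emph{condition} (H) if each such eigenvalue has a Hermitian matrix $H$ with the following two properties.
\begin{itemize}
\item The Hermitian part of $H(\sqrt\e\lambda-\Gamma_0)$ is positive definite, uniformly in the family.
\item Either $H=I$, or the eigenvalue keeps its multiplicity for $t$ near $t_0$.
\end{itemize}
Under \eqref{Ray}, condition (H) holds with $H=I$ for all $\lambda\ge0$.

\begin{theorem}[A priori estimate]\label{apriori}
Assume {\rm(H)} and let $\gamma>0$. If $\delta$ is small enough and $\e\le\e_0(\delta)$, then every solution with $X<\infty$ satisfies $X_0\le\gamma X$.
\end{theorem}

\subsection{Lower order estimate}

Multiply \eqref{lin} by $f(2x_3-1)v_3\br v^{-2}$ and integrate. This gives the crude trace bound $\iint j^2\ls\e^{-1}X^2$.

Next multiply \eqref{lin} by $\theta f/\e$. On the walls $R-jM$ vanishes for incoming $v$ and has zero mass flux. So the boundary integral is bounded below by a multiple of the boundary part of $\mathcal D$, up to a negligible multiple of $\iint j^2$. The transport term leaves
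$$
-\frac1{2\e}\iiint f^2\,v\cdot(W\nabla\theta-\theta\nabla M).
$$
Use $\int Mv_kv_l(1,E,E^2)dv=\delta_{kl}(1,0,\frac52)$. The part which is quadratic in $(p,w,c)$ equals $\e^{-1}\iint s\,w\cdot b$, up to a negligible error. By Lemma \ref{coll}(a), the remaining parts and the term from $\p_t(\theta/W)$ are $O(\tn R\mathcal D^{1/2}+\tn R^2+\sqrt\e\,\mathcal D)$. The microscopic term $Q(G,R)$ is paired only with $f^\perp$. Lemma \ref{coll} therefore gives
\begin{equation}\label{energy}
\lambda\iiint\theta Wf^2+c_0\mathcal D+\frac1\e\iint s\,w\cdot b\le o(X^2).
\end{equation}
It remains to estimate the last term on the left.

Let $\psi$ be a finite sum of products $\phi_k(t,x)\psi_k(t,x,v)$, where $\psi_k$ and $\nabla_{t,x}\psi_k$ are $O(\e^{-C}M^{-1/8})$. Testing \eqref{lin} with $\psi M/W$ gives
\begin{equation}\label{weak}
\iiint Mf\Big(\e(\lambda-\p_t)\psi-v\cdot\nabla\psi+\frac1\e L\psi\Big)+\int_\R\int_{\p\Omega}\int Mf\psi\,v\cdot n=\iiint\frac MW\big(2Q(G,R)+\e S\big)\psi .
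\end{equation}
This holds up to pairings of the $\phi_k$ with functions whose $L^2$ norm is a negligible multiple of $X$. Indeed, write $\LL R=\LL(Mf)+\eta\LL(\br v^{-q}f)$ and use the Cauchy inequality. Every error then contains a positive power of $1-M/W\le(\eta/M)^{1/8}$. For the same reason the term with $Q$ is negligible when $\psi$ is a collision invariant. We omit negligible errors from now on. The boundary integrand in \eqref{weak} is $j\int M\psi\,v\cdot n\,dv$ plus a pairing of $\psi$ with $R-jM$, whose norm is $O(\sqrt\e X_0)$.

We shall take Fourier transforms in $t$ of moment identities, and usually omit the hats. The letter $\X$ denotes a function $\X(\tau)\ge0$ with $\|\X\|_{L^2_\tau}\ls X$. It may be enlarged finitely many times. A \emph{coefficient} is a function $a(\varsigma(t),x)$, where $a$ and its first ten time derivatives are bounded uniformly in $\e$. The transform of $a(\varsigma(t),x)-a(t_0,x)$ is $O(\delta^2\br{\delta\tau}^{-10})$. Put
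$$
w^*(\tau)=\|\hat w(\tau)\|+\int\delta\br{\delta(\tau-\tau')}^{-4}\|\hat w(\tau')\|\,d\tau' .
$$
For small $\e$ we have $\lambda\ge1/\delta$ and $\ell^{1/2}\le\delta$. Young's inequality gives two rules.
\begin{itemize}
\item[(M1)] For a coefficient $a$ we have $\|\widehat{aw}-a(t_0)\hat w\|\ls\delta w^*$. Bounds of the form $h\X$ or $hw^*$, with $h=|z|^\alpha(1+\e^2|z|)^\beta$ and $|\alpha|+|\beta|\le2$, are preserved under multiplication by coefficients.
\item[(M2)] Let $\mathfrak m$ be a smooth compactly supported function of $|\zeta|$. As a Fourier multiplier, it commutes with coefficients up to $O(\e)$ in $L^2$. For $\alpha=0$ or $1$,
$$\|\mathfrak m\ell^\alpha w^*\|_{L^2_\tau}\le C\tn{\mathfrak m\ell^\alpha\hat w}+C_{\mathfrak m,\delta}\,\e\tn w .$$
\end{itemize}

\begin{lemma}\label{fluid}
Let $J=\frac12\int Mf|v|^2v\cdot n\,dv$ be the energy flux at the walls, and let $\bar p$ be the mean of $p$ over $\Omega$. At each frequency the following hold.

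{\rm(i)} For $g\in H^1(\Omega)$,
\begin{align}
\frac32\zeta\int pg-\frac52\int w\cdot\nabla g+\int_{\p\Omega}Jg&=O(\e\X\|g\|_1),\label{en}\\
\zeta\int sg+\frac52\int\widehat{w\cdot b}\,g+\int_{\p\Omega}Jg&=O(\e\X\|g\|_1).\label{ent}
\end{align}

{\rm(ii)} We have $\|p-\bar p\|\ls|\zeta|w^*+\e\X$. Moreover $p=p^\flat+p^\sharp$ with
$$\|p^\sharp\|+\ell\|\nabla p^\flat\|\ls\ell|\zeta|w^*+\e\X.$$

{\rm(iii)} Each of $g=c,\ w,\ \widehat{w\cdot b}$ splits as $g^\flat+g^\sharp$, with $g^\flat\in H^1_0(\Omega)$ and
$$\|g^\flat\|_1\ls(1+\e^2|z|)\X,\qquad\|g^\sharp\|\ls\e\X .$$
\end{lemma}

\pf For (i), take $\psi=\frac12|v|^2g$ and $\psi=\theta Eg$ in \eqref{weak}. All moments of $f^\perp$ are $O(\e\X)$.

The choice $\psi=\phi\cdot v$, with $\phi\in H^1_0$, gives
$$|\textstyle\int p\dv\phi|\ls|\zeta|w^*\|\phi\|+\e\X\|\phi\|_1.$$
Ne\v cas' inequality on $\Omega$ gives the first bound in (ii). For the second, apply the same inequality on overlapping boxes of side comparable to $\ell$. Obtain $p^\flat$ by gluing the means of $p$ on these boxes with a partition of unity.

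For (iii), take $\psi=P\kappa^{-1}\hat A\cdot\Phi$ and $\psi=P\mu^{-1}\hat B:\Phi$, where $\Phi\in H^1(\Omega)$ is a vector or a matrix. No boundary condition is imposed on $\Phi$. Since $\int M\psi v\,dv=0$, the boundary term is at most $C\sqrt\e\X\|\Phi\|_{L^2(\p\Omega)}\ls\X(\|\Phi\|+\e\|\nabla\Phi\|)$. With $h=\e/(1+\e^2|z|)$ we obtain, in the two cases,
$$
\Big|\int c\dv\Phi\Big|,\quad\Big|\int w\cdot\dv(\Phi+\Phi^T)^\circ\Big|\ \ls\ \frac\e h\,\X\big(\|\Phi\|+h\|\nabla\Phi\|\big).
$$
Extend $g=c$ or $w$ by zero to $\mathbb T^2\times\R$, and let $\Phi$ be the complex conjugate of $\nabla(1-h^2\Delta)^{-1}g$. The operators $\Delta$ and $\Delta+\frac13\nabla\dv$ are elliptic, so
$$\|\nabla(1-h^2\Delta)^{-1/2}g\|\ls\e\X/h.$$
Translations of length $O(h)$ therefore change $g$ by $O(\e\X)$ in $L^2$. In particular, the norm of $g$ on $\{d\ls h\}$ is $O(\e\X)$. Define $g^\flat$ by mollifying $g$ at the scale $h$ and cutting off at distance $h$ from the walls. The case of $w\cdot b$ follows from (M1). \qed

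\subsection{Estimate on the velocity}

At each frequency, define the acoustic part $w_a=\theta(t_0)\nabla\varphi$ of the velocity by
$$-\dv w_a=\tfrac35\zeta(p-\bar p),\qquad w_a\cdot n=0.$$
Then $\|w_a\|_1\ls|\zeta|\|p-\bar p\|$. Put
$$
Z=|\zeta|\big(\|p\|+\|s\|\big)+w^*+\e\X/\ell .
$$

\begin{lemma}\label{vel}
Let $N\ge1$. For $|\zeta|\le2N$, with constants depending on $N$ but not on $\delta$,
$$
|\zeta||\bar p|\ls\delta Z,\qquad|\zeta|\|s\|\ls|\zeta|\|p\|+w^*+\e\X/\ell,\qquad\|w-w_a\|\ls\delta Z .
$$
\end{lemma}

\pf Use \eqref{ent} with the test function $g\chi(d/\ell)$. Its $L^2$ norm is $O(\ell^{1/2}\|g\|_1)$, and its $H^1$ norm is $O(\ell^{-1/2}\|g\|_1)$. Hence
\begin{equation}\label{flux}
\Big|\int_{\p\Omega}Jg\Big|\ls\ell^{1/2}Z\|g\|_1 .
\end{equation}
Now \eqref{en} with $g=1$ gives the first claim. Next write $s=\frac52c^\flat+r$, where $\|r\|\ls\|p\|+\e\X$. Testing \eqref{ent} with the conjugate of $c^\flat$ gives
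$$
|\zeta|\|s\|^2\ls|\zeta|\|s\|\|r\|+w^*(\|s\|+\|r\|)+\e\X^2 ,
$$
which implies the second claim.

For the third, let $\phi\in H^2\cap H^1_0$ be divergence free and put $[\phi]=\|\phi\|_2+|z|\|\phi\|$. Note that $\|\nabla\phi\|\ls\ell[\phi]$. With $\theta_*=\theta(t_0)$ and $\mu_*=(\mu/P)(t_0)$, we claim that
\begin{equation}\label{dual}
\Big|\int w\cdot\big(z\theta_*^{-1}\phi-\dv(\mu_*\nabla\phi)\big)\Big|\ls\delta Z\,[\phi].
\end{equation}

\noindent\underline{\bf The test function.} Apply Lemma \ref{milne} with $S=0$ and $h=M_w\hat B_{k3}$, $k=1,2$. Replace $v$ by $-v$ and divide by $M_w$. We obtain a scalar $a_s(t,x')$ and decaying profiles $\Psi_k$, odd in $v'$, such that
$$
(-v_3\p_y+L_w)\Psi_k=0,\qquad \hat B_{k3}+a_sv_k+\Psi_k|_{y=0}=0\quad\text{for outgoing }v .
$$
For a time-dependent $\phi$ as above, use in \eqref{weak}
$$
\psi=\phi\cdot v+\e\hat B:\nabla\phi+\e\sum_{k=1,2}\Big(\chi(d)a_sv_k+\chi(d/\sqrt\e)\Psi_k|_{y=d/\e}\Big)\p_3\phi_k ,
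$$
with a similar sum for the other wall. On a wall the only nonzero entries of $\nabla\phi$ are $\p_3\phi_1$ and $\p_3\phi_2$. So there $\psi$ vanishes for outgoing $v$ and is odd in $v'$, and the boundary integral is zero.

In the interior, $v\cdot\nabla(\phi\cdot v)$ cancels $L\hat B:\nabla\phi$. The leading terms of the layer cancel each other, and $(L-L_w)\Psi_k$ carries a factor $\e\iota$. The pairing of $w$ with $v\cdot\nabla(\hat B:\nabla\phi)$ has the principal part $P^{-1}\mu\,w\cdot\Delta\phi$. After division by $\e$, identity \eqref{weak} thus expresses
$$\iint w\cdot\big(\theta^{-1}(\lambda-\p_t)\phi-P^{-1}\mu\Delta\phi\big)$$
as a sum of five kinds of terms. We list them with their bounds at a fixed frequency, writing $a$ for coefficients.

\begin{enumerate}
\item Moments of $f^\perp$, $\e R$ or $\e S$, paired with $\nabla\phi$, $\nabla^2\phi$ or $\e(\lambda-\p_t)\nabla\phi$. These are $O(\e\X[\phi])$.
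\item Products $aw$, paired with $\nabla\phi$ or $\e(\lambda-\p_t)\nabla\phi$. These are $O(\ell w^*[\phi])$.
\item Products $\iota aw$ and $\iota ac$, paired with $\nabla\phi$ or $\nabla^2\phi$. By Lemma \ref{fluid}(iii) and Hardy's inequality these are $O(\e\X[\phi])$.
\item The pressure terms $p\dv'(a\p_3\phi')$, where $\nabla'a$ is also a coefficient, and $\iota ap\nabla\phi$. There are no others, because the wall correction is odd in $v'$. In the first, integrate the contribution of $p^\flat$ by parts in $x'$. In the second, use $\|\iota^{1/2}g\|\ls\sqrt\e\|g\|_1$ for $g=p^\flat$ and $g=\nabla\phi$. By Lemma \ref{fluid}(ii) both are $O((\ell w^*+\e\X)[\phi])$.
\item The force $\int vS\,dv$, paired with $\phi$. Since $\|\phi\|\le\ell^2[\phi]$, this is $O(\e\X[\phi])$ by the definition of $X$.
\end{enumerate}

Let us check that $Q(G,R)$ fits this list. By Proposition \ref{profile}, $Q(F_1,W(p+cE))$ is the sum of a radial and an odd function. It is therefore orthogonal to $\hat BM/W$. By \eqref{G}, all other contributions of $Q(G,R)$ are of the kinds 1--4. Finally, freezing $\theta$ and $\mu/P$ at $t_0$ costs $O(\delta w^*[\phi])$ by (M1). This proves \eqref{dual}.

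\medskip
\noindent\underline{\bf The dual problem.} Given $g\in L^2(\Omega)^3$, solve
$$
z\theta_*^{-1}\phi-\dv(\mu_*\nabla\phi)+\nabla\Pi=g,\qquad\dv\phi=0,\qquad\phi|_{\p\Omega}=0,\qquad\textstyle\int\Pi=0 .
$$
The energy estimate and Stokes regularity give $[\phi]+\|\Pi\|_1\ls\|g\|$. By \eqref{dual}, \eqref{en} and \eqref{flux},
$$
\int w\cdot g=\frac35\zeta\int p\Pi+O(\delta Z\|g\|)=\int w_a\cdot\nabla\Pi+O(\delta Z\|g\|).
$$
Since $w_a/\theta_*$ is a gradient,
$$
\int w_a\cdot(\nabla\Pi-g)=\int w_a\cdot\dv(\mu_*\nabla\phi)=O(\ell^{1/2}\|w_a\|_1\|g\|).
$$
In the last step we integrated by parts and used $\|\nabla\phi\|_{L^2(\p\Omega)}\ls\ell^{1/2}[\phi]$. The third claim follows. \qed

\subsection{Estimate on the acoustic modes}

The acoustic operator has size $\e^{-1}$, so its coefficients cannot be frozen. Fix an eigenvalue $\omega^2>0$ of $\mathcal A(t_0)$. For small $\delta$, the spectral subspace of $\mathcal A(t)$ for the eigenvalues near $\omega^2$ has a smooth real orthonormal basis. Write it as a column $\ee(t,x)$. Then $\mathcal A\ee=\Lambda^2\ee$ with a real symmetric matrix $\Lambda(t)=\omega I+O(\delta)$. This formulation allows eigenvalues to cross.

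\begin{lemma}\label{amp}
There are a matrix $\Gamma(t)=\Gamma_0+O(\delta)$ and a vector of test functions $\psi$ such that $\am(t)=\iint Mf\psi\,dv\,dx$ satisfies, in $L^2_t$,
\begin{gather}
\e(\lambda+\p_t)\am-(i\Lambda+\sqrt\e\,\Gamma)\am=\e\iint\frac MWS\psi+\e^{3/4}\int a_1(p,w,c)\,dx+O(\e X_0),\label{ode}\\
\re\am=\frac35\int p\,\ee\,dx+\e^{1/4}\int a_2(p,w,c)\,dx+O(\e X_0).\label{rea}
\end{gather}
Here $a_1,a_2$ are matrices of coefficients with values in $L^2(\Omega)$, and $\tn\am\ls\tn R$.
\end{lemma}

\pf For functions $\pp,\sigma,\phi$ of $(t,x)$, put $g=\frac25(\pp-\sigma)$ and
$$
\psi=\theta\pp+\theta gE+\phi\cdot v+\e\big(\theta\hat A\cdot\nabla g+\hat B:\nabla\phi\big).
$$
A direct computation gives
\begin{align}
\int Mf\psi\,dv&=p\Big(\frac35\pp+\frac25\sigma\Big)-c\sigma+\frac{w\cdot\phi}\theta+\cdots,\label{I1}\\
\int Mf\Big(v\cdot\nabla\psi-\frac1\e L\psi\Big)dv&=p\dv\phi+\e\frac{\kappa\theta}Pc\,\Delta g\notag\\
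&\quad+w\cdot\Big(\nabla\pp+\sigma b+\frac{\e\mu}P\big(\Delta\phi+\tfrac13\nabla\dv\phi\big)\Big)+\cdots.\label{I2}
\end{align}
The dots stand for $\e$ times products of $(p,w,c)$ with $\nabla(g,\phi)$, and of moments of $f^\perp$ with $\nabla(g,\phi)$ or $\nabla^2(g,\phi)$. We want \eqref{I2} to equal $(\zeta_0+\sqrt\e\,\Gamma)$ times \eqref{I1}, where $\zeta_0=i\Lambda$. Away from the walls, $\pp=\ee$, $\sigma=0$ and $\phi^0=\zeta_0^{-1}\theta\nabla\ee$ achieve this at leading order.

At each wall let $y=d/\sqrt\e$ and $\alpha=e^{i\pi/4}(\Lambda/D)^{1/2}$. With all functions evaluated on the wall, set
\begin{gather*}
\sigma=e^{-\alpha y}\ee,\qquad
\phi^b=\zeta_0^{-1}\Big(\frac{e^{-\alpha y}-e^{-\alpha y/\sqrt\PR}}{1-\PR}\,\ee\,\nabla'\theta-e^{-\alpha y/\sqrt\PR}\,\theta\nabla'\ee\Big),\\
V(y)=\int_y^\infty\Big(\frac25\zeta_0\sigma-\dv'\phi^b\Big)dy .
\end{gather*}
(The quotient is read as a limit if $\PR=1$, so the value of $\PR$ plays no role.) These profiles solve
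$$
D\sigma_{yy}=\zeta_0\sigma,\qquad P^{-1}\mu\,\phi^b_{yy}+\sigma b'=\zeta_0\phi^b/\theta,
$$
with $\sigma=\ee$ and $\phi^b=-\phi^0$ at $y=0$. Multiply all layer terms by $\chi(d)$ and take
$$
\pp=\ee+\sqrt\e\Big(\pp^1+\p_d\log\theta\int_y^\infty\sigma\,dy\Big),\qquad\phi=\phi^0+\phi^b+\sqrt\e\,(Vn+\phi^1).
$$
The smooth correctors must satisfy
$$
\theta\nabla\pp^1=\zeta_0\phi^1+\Gamma\phi^0,\qquad\dv\phi^1=\tfrac35(\zeta_0\pp^1+\Gamma\ee),\qquad\phi^1\cdot n=-V(0).
$$
Put $\pp^1=\mathfrak q+\Gamma\zeta_0^{-1}\ee$ and $\phi^1=\zeta_0^{-1}\theta\nabla\mathfrak q$. The conditions become the Neumann problem
$$
-\zeta_0^{-1}(\mathcal A-\Lambda^2)\mathfrak q=(\Gamma+\Lambda\Gamma\Lambda^{-1})\ee,\qquad\zeta_0^{-1}\theta\p_n\mathfrak q=-V(0).
$$
It has a unique solution with components orthogonal to those of $\ee$ exactly when
$$
\tfrac35(\Gamma+\Lambda\Gamma\Lambda^{-1})=-\int_{\p\Omega}V(0)\,\ee^T .
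$$
This determines $\Gamma(t)$, since $\Lambda=\omega I+O(\delta)$. We have
$$
\int_0^\infty\phi^bdy=\zeta_0^{-1}\alpha^{-1}\Big(\frac{\ee\,\nabla'\theta}{1+\sqrt\PR}-\sqrt\PR\,\theta\nabla'\ee\Big),
$$
and $\zeta_0^{-1}\alpha^{-1}=-(1+i)\sqrt{D/2}\,\omega^{-3/2}$ at $t_0$. An integration by parts on the walls gives $\Gamma(t_0)=\Gamma_0$.

With these choices, the coefficients of $p,w,c$ in \eqref{I2} equal $(\zeta_0+\sqrt\e\,\Gamma)$ times those in \eqref{I1}, up to $O(\e+\sqrt\e\,e^{-cy})$. This error is $O(\e^{3/4})$ in $L^2(\Omega)$. Moreover $\|\nabla(g,\phi)\|\ls\e^{-1/4}$ and $\|\nabla^2(g,\phi)\|\ls\e^{-3/4}$, so the dots have the form allowed in \eqref{ode}. The term $\e\p_t\psi$ contributes $O(\e X_0)$.

On the walls, $\int M\psi\,v\cdot n\,dv=\phi\cdot n=0$ and $\psi=\theta\pp+O(\sqrt\e)$. Since $R-jM$ has zero mass flux, the boundary term is $O(\e X_0)$. Thus \eqref{weak} gives \eqref{ode}. Finally \eqref{rea} follows from \eqref{I1}, because $\phi^0$ is purely imaginary and the layers are $O(\e^{1/4})$ in $L^2(\Omega)$. \qed

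\subsection{Proof of the a priori estimate}

We split the singular term in \eqref{energy} into the ranges $|\zeta|\le c_1$, $c_1\le|\zeta|\le N$ and $|\zeta|\ge N$. The parameters are chosen in the order $c_1$, $N$, $N_1$, $\delta$, $\e$, where $N_1$ appears in the last step.

\medskip
\noindent\underline{\bf Low frequencies.} Let $|\zeta|\le2c_1\le2$. Lemma \ref{fluid}(ii) gives $|\zeta|\|p-\bar p\|\ls c_1^2w^*+\e\X$. By Lemma \ref{vel} with $N=1$,
$$
Z\ls w^*+\e\X/\ell,\qquad\|w\|\ls(\delta+c_1^2)w^*+\delta\e\X/\ell .
$$
Let $\mathfrak m$ equal $1$ for $|\zeta|\le c_1$ and vanish for $|\zeta|\ge2c_1$. Multiply by $\mathfrak m\ell/\e$, use (M2), and fix $c_1$ small. We get $\|\mathfrak m\ell w^*/\e\|_{L^2_\tau}\ls\delta X$ and $\|\mathfrak m\ell Z/\e\|_{L^2_\tau}\ls X$. Since $\|s\|\le\ell^2Z/\e$,
\begin{equation}\label{low}
\frac1\e\int_{|\zeta|\le c_1}\|s\|\,w^*\,d\tau\ls\delta X^2 .
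\end{equation}

For $|\zeta|\ge c_1$ put $g=\widehat{w\cdot b}$ and $\tilde s=s+\frac52g/\zeta$. With $(\cdot,\cdot)$ the inner product of $L^2(\Omega)$,
$$
\frac25\lambda\|s\|^2+\frac1\e\re(g,s)=\frac25\re\big(z(\tilde s,s)\big)\ge\frac25\lambda\|\tilde s\|^2-\frac1\e|(\tilde s,g)| .
$$
Also $\|s\|\le\|\tilde s\|+Cw^*/c_1$. Hence \eqref{energy}, \eqref{quad} and \eqref{low} imply
\begin{equation}\label{red}
X_0^2\ls\frac1\e\int_{|\zeta|\ge c_1}|(\tilde s,g)|\,d\tau+\delta X^2 .
\end{equation}
By \eqref{ent},
\begin{equation}\label{st}
\e^{-1}|(\tilde s,h)|\ls|\zeta|^{-1}\X\|h\|_1\qquad\text{for }h\in H^1_0(\Omega).
\end{equation}

\noindent\underline{\bf High frequencies.} Split $g=g^\flat+g^\sharp$ by Lemma \ref{fluid}(iii), and use \eqref{st} for $g^\flat$. This gives
\begin{equation}\label{high}
\frac1\e\int_{|\zeta|\ge N}|(\tilde s,g)|\,d\tau\ls\Big(\frac1N+\e\Big)X^2+\tn R\,X ,
\end{equation}
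with a constant independent of $N$. Fix $N$ so that this contributes at most $\frac12\gamma^2X^2$ to $X_0^2$.

\medskip
\noindent\underline{\bf Acoustic frequencies.} Now let $\mathfrak m$ equal $1$ for $c_1\le|\zeta|\le N$ and be supported in $\frac12c_1\le|\zeta|\le2N$. On this support $\ell\approx\sqrt\e$ and $\|(p,w,c,\tilde s)\|\ls Z$. Lemma \ref{vel} gives $Z\ls\|p\|+w^*+\sqrt\e\X$ and $\|w\|\ls\|p\|+\delta Z$. By (M2),
\begin{equation}\label{Zp}
\|\mathfrak mZ\|_{L^2_\tau}\ls\tn{\mathfrak mp}+\sqrt\e X .
\end{equation}

Expand $p$ in the eigenfunctions of $\mathcal A(t_0)$. Its mean is $O(\delta Z)$. By Lemma \ref{fluid}(ii), $\|p^\sharp\|\ls\sqrt\e Z$ and $\|\nabla p^\flat\|\ls Z$. So the modes with $\omega>N_1$ contribute $O((N_1^{-1}+\sqrt\e)Z)$ in total.

For each of the finitely many $\omega\le N_1$, apply $\mathfrak m$ to \eqref{ode}. By (M2),
$$
\tn{\big(\e(\lambda+\p_t)-i\Lambda-\sqrt\e\,\Gamma\big)\mathfrak m\am}\ls\e^{3/4}\|\mathfrak mZ\|_{L^2_\tau}+\e X .
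$$
Take the real part of the inner product with $H\mathfrak m\am$. In both cases of (H), the matrix $H$ commutes with $\Lambda(t)$. So the terms with $\p_t$ and $i\Lambda$ drop out, and for small $\delta$
$$
\tn{\mathfrak m\am}\ls\e^{1/4}\|\mathfrak mZ\|_{L^2_\tau}+\sqrt\e X .
$$
The multiplier $\mathfrak m$ is even in $\tau$, so it commutes with taking real parts. Use \eqref{rea}, and replace $\ee(t)$ by $\ee(t_0)$ at the cost $O(\delta\tn{\mathfrak mp}+\e X)$. Altogether,
$$
\tn{\mathfrak mp}\le\big(CN_1^{-1}+C_{N_1}\delta\big)\|\mathfrak mZ\|_{L^2_\tau}+C_{N_1}\sqrt\e X .
$$
Fix $N_1$ large and take $\delta$ small. Then \eqref{Zp} gives $\|\mathfrak mZ\|_{L^2_\tau}\ls\sqrt\e X$, with a constant independent of $\delta$.

Finally put $h=(1-\chi(d/\sqrt\e))\,w_a\cdot b(t_0)\in H^1_0$. Since $\|w_a\|_1\ls Z$, we have $\|h\|_1\ls\e^{-1/4}Z$. Lemma \ref{vel} and (M1) give $\|g-h\|\ls\delta Z$. By \eqref{st},
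$$
\frac1\e\int_{c_1\le|\zeta|\le N}|(\tilde s,g)|\,d\tau\ls\int\mathfrak m^2\Big(\e^{-1/4}\X Z+\frac\delta\e Z^2\Big)d\tau\ls\delta X^2 .
$$
With \eqref{red} and \eqref{high} we obtain $X_0^2\le(\frac12\gamma^2+C\delta)X^2$. This proves Theorem \ref{apriori}. \qed

\section{The Proof of Main Result}

We return to the unweighted unknowns. The first step is a forward bound with a polynomial loss.

\begin{lemma}\label{window}
Suppose that {\rm(H)} holds at $t_0$ for all $\lambda\ge\lambda_\e$, where $\lambda_\e\ge\log\frac1\e$. There is $\delta>0$ such that, for small $\e$ and $[t_1,t_2]\subset[t_0-\delta,t_0+\delta]$, solutions of \eqref{lin}, \eqref{BC} satisfy
$$
\sup_{[t_1,t_2]}\|R\|_\infty\le\e^{-5}e^{\lambda_\e(t_2-t_1)}Y,\qquad Y=\|R(t_1)\|_\infty+\sup_{[t_1,t_2]}\|S/\nu\|_\infty .
$$
\end{lemma}

\pf Take $t_1$ as the origin of time. On $[0,\e^2]$ we have $\|R\|_\infty\ls Y$ by Lemma \ref{Linf}. Multiply $R$ by a cutoff that rises from $0$ to $1$ on this interval. The product $\tilde R$ vanishes for $t\le0$ and has a source with $\tn{\tilde S}_-\ls\e^{-1}Y$. Continue $\tilde R$ beyond $t_2$ as a solution of the localized equation with zero source.

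For each $\lambda\ge\lambda_\e$ at which $X$ is finite, Theorem \ref{apriori} with $\gamma=\frac12$ gives
\begin{equation}\label{L2}
\tn{e^{-\lambda t}\tilde R}\le X_0\le C\e^{-1}\tn{e^{-\lambda t}\tilde S}_- .
\end{equation}
By Lemma \ref{Linf}, $X$ is finite for large $\lambda$. If it is finite at $\lambda$, apply \eqref{L2} to $e^{\e^2\min(t,k)}\tilde R$. The additional source has a factor $\e^2$ and is absorbed. Letting $k\to\infty$ shows that $X$ is finite on $[\lambda-\e^2,\lambda]$. So \eqref{L2} holds at $\lambda_\e$. Since $[\tilde R]\ls\e^{-5/2}\tn{\mathbf 1_{[0,t_2]}\tilde R}$, Lemma \ref{Linf} completes the proof. \qed

\noindent\textbf{Proof of Theorem \ref{main}}: By \eqref{Ray}, Lemma \ref{window} applies at every $t_0\in[0,T]$ with $\lambda_\e=\log\frac1\e$. Cover $[0,T]$ by finitely many of its intervals. We obtain $m_1$ such that
\begin{equation}\label{glob}
\sup_{[0,T]}\|R\|_\infty\le\e^{-m_1}\Big(\|R(0)\|_\infty+\sup_{[0,T]}\|S/\nu\|_\infty\Big).
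\end{equation}
The exponent $m_1$ does not depend on $n$. Indeed, changing $n\ge1$ changes $G$ by $O_n(\e^2\varpi)$, so the constants in \eqref{G} are independent of $n$ once $\e$ is small.

Put $m=m_1+3$ and let $n\ge2m$. For the nonlinear problem, \eqref{resid} and Lemma \ref{coll}(b) give
$$\|S/\nu\|_\infty\ls\e^{-2}\|R\|_\infty^2+\e^n .$$
By \eqref{glob}, the fixed point map sends the ball of radius $\e^{n-m}$ into itself. Its Lipschitz constant there is $O(\e^{n-m-m_1-2})=O(\e)$. This proves existence, uniqueness and \eqref{err}. Taking moments and using \eqref{G} gives \eqref{conv}.

It remains to prove that the negative part $F^\e_-$ vanishes. We have $F^\e=PM+O(\e\varpi)$. So $F^\e>0$ for $|v|\le r_0$, the incoming wall values are positive, and the collision frequency of $F^\e$ is $\nu(1+O(\e))$. For $|v|\ge r_0$, Lemma \ref{coll} gives
$$
Q^+(F^\e,F^\e)\ge-2Q^+(|F^\e|,F^\e_-)\ge-\big(\tfrac14+O(\e)\big)\nu\varpi\|F^\e_-\|_\infty .
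$$
Integration along characteristics yields $\sup_t\|F^\e_-\|_\infty\le\frac12\sup_t\|F^\e_-\|_\infty$. Hence $F^\e\ge0$. \qed

\noindent\textbf{Proof of Corollary \ref{cor}}: The integrand in \eqref{Ray} is at most $\theta_w^{3/4}$ times
$$
\frac{\sqrt2\,|\nabla'\theta_w|}{1+\sqrt\PR}\,|e||\nabla'e|-\sqrt\PR\,\theta_w|\nabla'e|^2-\frac25\omega^2|e|^2 .
$$
This form is negative definite if
\begin{equation}\label{negdef}
|\nabla'\theta_w|^2<\tfrac45\sqrt\PR\,(1+\sqrt\PR)^2\theta_w\omega^2 .
\end{equation}
Since $\omega^2\ge\frac53k_\Omega^2\min\theta$, this follows from \eqref{suff}. By unique continuation, a Neumann eigenfunction cannot vanish on all of $\p\Omega$. This proves (i). In case (ii), induction and the last assertion of Lemma \ref{linghost} show that all $F_k$ and $K_k$ with $k\ge1$ can be taken to vanish at $t=0$. \qed

\noindent\textbf{Proof of Theorem \ref{converse}}: Each eigenvalue of $\mathcal A(t)$ has locally constant multiplicity on an open dense set of times. By Baire's theorem we can choose $t_0\in(0,T)$ at which this holds for all eigenvalues, and at which the given simple mode $e$ is still amplified. Denote its frequency by $\omega(t)$ and its scalar growth coefficient by $\Gamma(t)$, so that $\re\Gamma(t_0)>0$.

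Choose $0<\lambda_0<\frac13\re\Gamma(t_0)$ different from the real parts of the eigenvalues of all the matrices \eqref{Gamma}. These form a countable set. Lyapunov's inertia theorem provides the matrices $H$, so (H) holds for $\lambda=\lambda_0/\sqrt\e$. Moreover \eqref{negdef} holds for all but finitely many $\omega$. Hence (H) also holds, with $H=I$, for all $\lambda\ge\lambda_1/\sqrt\e$ if $\lambda_1$ is large.

We produce the datum by a weak forcing that acts just before $t_0$.\medskip
\noindent\underline{\bf Construction of the solution.} Measure time from $t_0-\sqrt\e$, and put $R=F-F^{[n']}$ with $n'=n+11$. Start from the positive part of $F^{[n']}$ and add to \eqref{BE} the source $\e S_1$, where
$$
S_1=\e^{n+8}\chi_0\Big(\frac t{\sqrt\e}\Big)\cos\Big(\frac1\e\int_0^t\omega\Big)\,\mathbf 1_{|v|\le1}\,v\cdot\nabla e_* .
$$
Here $e_*$ and $\Gamma_*$ denote $e$ and $\Gamma$ at the time $t_0$. The real function $\chi_0\in C_c^\infty(\frac12,1)$ is chosen with $\int\chi_0(r)e^{-\Gamma_*r}dr\ne0$.

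Lemma \ref{window} with $\lambda_\e=\lambda_1/\sqrt\e$, and the fixed point argument above, give a solution on $[0,\sqrt\e]$ with $\|R\|_\infty\ls\e^{n+3}$. After that time there is no forcing. By Lemma \ref{Linf} we can continue the solution in steps of length $\e^2$. On each step the norm grows at most by a fixed factor, apart from the residual. Stop at the first step where $\|R\|_\infty\ge c_2\e^4$, or at the time $(n+8)\lambda^{-1}\log\frac1\e$ with $\lambda=\lambda_0/\sqrt\e$, whichever comes first. Call this time $t_2$. For small $c_2$ we have $\|R\|_\infty\le\e^4$ on $[0,t_2]$. The solution is nonnegative by the argument in the proof of Theorem \ref{main}, since $S_1=0$ for $|v|>r_0$.

\medskip
\noindent\underline{\bf Growth of the solution.} Multiply $R$ by a cutoff which equals $1$ on $[\e^2,t_2-\e^2]$ and vanishes outside $[0,t_2]$. The product solves \eqref{lin} with a source $S_1+S_2$. In the norms of Section 3, with the weight $e^{-\lambda t}$,
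\begin{equation}\label{S2}
\tn{S_1}_-\approx\e^{n+8+1/4},\qquad\tn{S_2}_-\ls\e^2X_0+\e^{n'-1}+\e^3e^{-\lambda t_2}.
\end{equation}
The three terms in $S_2$ come from $Q(R,R)$, from the residual and the initial cutoff, and from the final cutoff. By nonstationary phase, $\hat S_1$ is negligible for $|\zeta|\le\omega_1/2$. Theorem \ref{apriori} therefore gives
\begin{equation}\label{X0}
X_0\le3\gamma\tn{S_1}_-+C\e^{-1}\tn{S_2}_- .
\end{equation}

Divide \eqref{ode} for the amplified mode by $\e$. Its error terms become $O(X_0)$ in $L^2_t$, because $\e^{-1/4}\approx\lambda^{1/2}$. Multiply by
$$\exp\Big(\lambda t-\int_0^t\big(i\omega/\e+\Gamma/\sqrt\e\big)\Big),$$
whose norm in $L^2(0,\infty)$ is $O(\e^{1/4})$, and integrate over $t>0$. The left side is the integral of a derivative, and it vanishes because $\am$ has compact support. The contribution of $S_1$ has modulus
$$
\e^{n+8+1/2}\Big(C\Big|\int\chi_0(r)e^{-\Gamma_*r}dr\Big|\int\theta|\nabla e_*|^2dx+o(1)\Big)\approx\e^{1/4}\tn{S_1}_-,\qquad C>0 .
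$$
Hence $\tn{S_1}_-\ls X_0+\tn{S_2}_-$, with a constant independent of $\gamma$. Take $\gamma$ small and use \eqref{X0} and \eqref{S2}. We obtain
$$
\e^{n+8+1/4}\ls\e^{n+9}+\e^2e^{-\lambda t_2}.
$$
This is impossible if $e^{-\lambda t_2}=\e^{n+8}$. Therefore $\|R(t_2)\|_\infty\ge c_2\e^4$.

Lemma \ref{Linf} on $[\sqrt\e,t_2]$ now gives $\sup_{t,x}\int|R|dv\ge c\e^4$. Since $\|F^{[n']}-F^{[n]}\|_\infty\ls\e^{n+2}$, the restriction of $F$ to this interval has all the stated properties. \qed

\end{document}
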